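\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bfm}[1]{\boldsymbol{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem{hypothesis}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\M{\mathbb M}\def\E{\mathbb E}
\def\one{\mathbf 1}\def\Tr{\operatorname{Tr}}
\def\cS{\mathcal S}\def\cL{\mathcal L}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cN{\mathcal N}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title{Scaling limits for spin waves in long-range quantum ferromagnets at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the real-time fluctuations of the quantum Heisenberg ferromagnet on $\Z^d$ with couplings decaying like $|x|^{-d-\alpha}$, $0<\alpha<\min(2,d)$, for every spin and at every temperature where the spontaneous magnetization $m$ is positive. We prove that the rescaled transverse spin field converges to a Gaussian solution of a fractional Schr\"odinger equation: long spin waves are undamped, and their frequency is exactly $c_{d,\alpha}\,m\,|k|^\alpha$. No noise is added to the dynamics and no ergodic hypothesis is made on it.\\
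\noindent{\bf Keywords}: Heisenberg ferromagnet; spin waves; long-range interactions; equilibrium fluctuations; homogenization; scaling limit.
\end{abstract}

\section{Introduction}

Take a Heisenberg ferromagnet of spin $s$ in its fully polarized ground state and lower one spin. The excitation obeys a linear equation: a plane wave with wave vector $k$ oscillates forever at the frequency $s\sum_xJ(x)(1-\cos k\cdot x)$, where $J$ is the exchange coupling. These are the spin waves of Bloch \cite{bloch}. Suppose now that the magnet is held at a fixed temperature below the Curie point, so that the wave must cross a positive density of thermal excitations. Does a long wave still propagate? If so, at which frequency? Dyson \cite{dyson56} studied these questions by a low temperature expansion. Tyablikov's decoupling approximation \cite{tyablikov} suggests replacing $s$ by the spontaneous magnetization. The hydrodynamic theory of Halperin and Hohenberg \cite{hh} predicts that long waves are sharply defined in the whole ordered phase. Proving this prediction means deriving a linearized hydrodynamic equation from a Hamiltonian evolution, and such a derivation usually rests on an ergodic hypothesis that cannot be checked (see \cite{doyon} for what can be said without one).

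Much of the rigorous work concerns statics. The spin-wave formula for the free energy is known as the temperature tends to $0$, see \cite{cgs} and, for planar models including long-range ones, \cite{klippel}. Spontaneous magnetization of the nearest-neighbour model in $d\geq3$ was obtained only recently \cite{oai1,oai2}, reflection positivity \cite{dls,fils} being unavailable for the quantum ferromagnet \cite{speer}. For classical abelian spins, Gaussian spin-wave behaviour at vanishing or low temperature is studied in \cite{nw,dw}. On the dynamical side, Goldstone theorems \cite{lpw} constrain the spectrum but do not produce a dispersion law. The closest results deal with limits of large spin or of mean-field type \cite{mv,fkl}, or with low energy wave packets on the chain \cite{knpp}. We know of no derivation of propagating spin waves in which the spin, the interaction and the positive temperature are all kept fixed.

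We give one here for the Hamiltonians
$$H=-\sum_{\{x,y\}\subset\Z^d}J(x-y)\,S_x\cdot S_y,\qquad J(x)\sim|x|^{-d-\alpha},\quad 0<\alpha<\min(2,d).$$
Let $m>0$ be the spontaneous magnetization at inverse temperature $\beta$. We show that, on distances $L$ and times $L^\alpha$, the field $S^1_x-iS^2_x$ converges after normalization to the stationary Gaussian solution of
$$\partial_t\Psi=i\,m\,\cL\Psi,\qquad \cL=c_{d,\alpha}(-\Delta)^{\alpha/2},$$
whose real and imaginary parts have covariance $(\beta\cL)^{-1}$. The response function converges too, so Tyablikov's formula is asymptotically exact for these models. In dimensions $1$ and $2$ this covers every power law for which the model can be magnetized \cite{bruno}.

The idea comes from the work of Rhodes and Vargas \cite{rv} on symmetric jump processes in a random medium. They observed that no corrector is needed when the jump kernel has infinite variance. The drift due to the short jumps is antisymmetric, so it is controlled by a truncated second moment of the kernel, which is negligible on the superdiffusive scale. The long jumps see only spatial averages of the medium, which the ergodic theorem computes. In our setting the bonds play the role of the jumps, the spin current that of the drift, and the spins themselves form the medium. Only \emph{spatial} ergodicity is used, which is why no hypothesis on the dynamics is needed. Two further ingredients are required. The bound on antisymmetric functionals is obtained from a diamagnetic inequality, and the size of the field, which is not known in advance, is controlled by chaining that bound over all scales. A similar absence of renormalization was found by Garban \cite{garban} for the discrete Gaussian chain at high temperature.

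Section \ref{statement} describes the model and states Theorem \ref{main}. Section \ref{sec:dirichlet} contains the bound on currents, and Section \ref{sec:medium} turns the equilibrium state into a stationary random field. Its ergodic properties are studied in Section \ref{sec:ergodic}. Section \ref{sec:tight} establishes tightness, Section \ref{sec:corr} replaces the current by a linear function of the field, and Section \ref{sec:homog} proves the theorem. The more technical proofs are postponed to the appendices.

\section{Statement of the problem}\label{statement}

\subsection*{Quantum spins}
Fix $d\geq1$ and $s\in\{\frac12,1,\frac32,\dots\}$. Each site $x\in\Z^d$ carries a copy of $\mathbb C^{2s+1}$ with spin operators $S_x=(S^1_x,S^2_x,S^3_x)$, normalized by $[S^1_x,S^2_x]=iS^3_x$ and $S_x\cdot S_x=s(s+1)$. The norm closure of the local observables is denoted by $\mathfrak A$, and $S_B=\sum_{x\in B}S_x$.

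\noindent{\bf Notations.} $\cS$ is the space of complex Schwartz functions on $\R^d$, and $\cS_0$ the subspace of those whose Fourier transform vanishes near $0$. We identify $\mathbb C$ with $\R^2$, so that $f\cdot g=\Re(\bar fg)$, $f\cdot S^\perp_x=(\Re f)S^1_x+(\Im f)S^2_x$ and $\langle f,g\rangle=\int f\cdot g$. The scaling parameter is $L\geq1$. Constants $C$ never depend on $L$. They may depend on $d,s,J,\beta$, and on the test functions unless the norms of these are displayed.

\subsection*{Structure of the couplings}
\begin{hypothesis}\label{decay}{\bf Long-range ferromagnetism.}
The function $J:\Z^d\to\R$ is even, $J(0)=0$, $J(x)>0$ for $x\neq0$, and there is $0<\alpha<\min(2,d)$ such that $|x|^{d+\alpha}J(x)\to1$ as $|x|\to\infty$.
\end{hypothesis}
Thus $C^{-1}\leq|x|^{d+\alpha}J(x)\leq C$ for $x\neq0$, and $\bar J=\sum_xJ(x)$ is finite. The limiting operator is
\begin{equation}\label{defL}
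\cL g(\xi)=\int_{\R^d}\Big(g(\xi)-\frac{g(\xi+z)+g(\xi-z)}2\Big)\frac{dz}{|z|^{d+\alpha}},
\end{equation}
with Fourier multiplier $\psi(k)=\int(1-\cos k\cdot z)|z|^{-d-\alpha}dz=c_{d,\alpha}|k|^\alpha$. Since $\alpha<d$, the norm
$$\|f\|_-^2=\int_{\R^d}\frac{|\hat f(k)|^2}{\psi(k)}\frac{dk}{(2\pi)^d}$$
is finite on $\cS$. The completion is a real Hilbert space $\mathcal K$ with inner product $\langle\cdot,\cdot\rangle_-$. The group $f\mapsto e^{it\cL}f$ acts isometrically on $\mathcal K$ and preserves $\cS_0$.

\subsection*{Dynamics and equilibrium states}
Let $\Lambda_n$ be a centered cube of side $n$, regarded as a torus, and let $J_n(x)=\sum_{z\in\Z^d}J(x+nz)$. For $h\geq0$, $\omega_{n,h}$ is the Gibbs state at inverse temperature $\beta$ of
$$H_{n,h}=-\sum_{\{x,y\}\subset\Lambda_n}J_n(x-y)\,S_x\cdot S_y-h\sum_{x\in\Lambda_n}S^3_x .$$
A \emph{plus state} is a weak$^*$ limit point, as $h\downarrow0$, of weak$^*$ limit points of $\omega_{n,h}$ as $n\to\infty$. We use the following classical facts on summable pair interactions (see \cite[Sections 4.3, 5.3 and 6.2]{br} and \cite{israel}).

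\smallskip
(F1) The formal Hamiltonian $H$ generates a strongly continuous group $(\tau_t)$ of automorphisms of $\mathfrak A$. Its generator $\delta$ is a closed derivation, given on local observables by $\delta A=i[H,A]$.

(F2) The pressure $P(h)=\lim_n(\beta n^d)^{-1}\log\Tr e^{-\beta H_{n,h}}$ exists, is convex, and is unchanged if free boundary conditions are used. Let $m=m(\beta)=P'(0+)$. Every plus state $\omega$ is a translation invariant $\beta$-KMS state for $\tau$, and $\omega(S_0)=me_3$.

(F3) Every translation invariant $\beta$-KMS state is an average of ergodic ones. Each of these, say $\omega'$, satisfies $P(h)\geq P(0)+h\,\omega'(u\cdot S_0)$ for all unit vectors $u$, and $|B|^{-2}\omega'(S_B\cdot S_B)\to|\omega'(S_0)|^2$ along growing cubes $B$.

\begin{hypothesis}\label{order}{\bf Ordered phase.}
The inverse temperature $\beta\in]0,\infty[$ is such that $m(\beta)>0$.
\end{hypothesis}

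\subsection*{Main result}
For $f\in\cS$, we define the fluctuation operator, its exponential, and the operator creating a spin wave:
$$\Phi_L(f)=L^{-\frac{d+\alpha}2}\sum_xf(x/L)\cdot S_x^\perp,\qquad W_L(f)=e^{i\Phi_L(f)},\qquad S^-_L(f)=\sum_xf(x/L)(S^1_x-iS^2_x).$$

\begin{theorem}\label{main}
Suppose that Assumptions \ref{decay} and \ref{order} hold, and let $\omega$ be a plus state.

{\bf 1) Fluctuation field:} for all $r\geq1$, $t_1,\dots,t_r\in\R$ and $f_1,\dots,f_r\in\cS$,
\begin{equation}\label{mainone}
\lim_{L\to\infty}\omega\Big(\prod_{l=1}^r\tau_{t_lL^\alpha}\big(W_L(f_l)\big)\Big)=\exp\Big(-\frac1{2\beta}\Big\|\sum_{l=1}^re^{it_lm\cL}f_l\Big\|_-^2\Big).
\end{equation}

{\bf 2) Response function:} for all $t\in\R$ and $f,f'\in\cS$,
\begin{equation}\label{maintwo}
\lim_{L\to\infty}L^{-d}\,\omega\Big(\big[S^-_L(f)^*,\tau_{tL^\alpha}(S^-_L(f'))\big]\Big)=2m\int_{\R^d}\overline{\hat f(k)}\,\hat f'(k)\,e^{itm\psi(k)}\frac{dk}{(2\pi)^d}.
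\end{equation}
\end{theorem}

\begin{remark}
Let $\Xi$ be the centered Gaussian process indexed by $\mathcal K$ with covariance $\beta^{-1}\langle\cdot,\cdot\rangle_-$, and write $f_t=e^{itm\cL}f$. Formula \eqref{mainone} says that $\tau_{tL^\alpha}\Phi_L(f)$ converges to $\Xi(f_t)$ in the sense of noncommutative central limit theorems \cite{gvv}. The equal-time law depends neither on $s$ nor on $m$. Formula \eqref{maintwo} says that, in the limit, all the spectral weight of the response lies on the frequency $m\psi(k)$.
\end{remark}

\begin{remark}
Part 1) is a statement on laws, and we do not claim that $\omega(\Phi_L(f)^2)$ converges. We do not treat $\alpha\geq2$ or nearest-neighbour couplings either. When $J$ has a finite second moment, the short bonds survive in the limit and a corrector should appear, as in the diffusive case of \cite{rv}.
\end{remark}

\subsection*{Applications}
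The next lemma is included only to show that Assumption \ref{order} can be met for every $J$ and $s$. It is not used in the proof of Theorem \ref{main}, and we make no claim of priority for it.

\begin{lemma}{\bf Low temperatures.}\label{lowT}
Under Assumption \ref{decay}, $m(\beta)\to s$ as $\beta\to\infty$.
\end{lemma}

\begin{example}{\bf Dipolar decay in the plane.}
For $d=2$ and $J(x)=|x|^{-3}$, we have $\psi(k)=2\pi|k|$. Time and space are rescaled alike, and spin waves travel at speed $2\pi m(\beta)$ in the whole ordered phase.
\end{example}

\begin{example}{\bf Weak tails.}
Let $J(x)=J_0\one_{|x|=1}+\kappa|x|^{-d-\alpha}$ with $J_0\geq0$ and $\kappa>0$. After changing the units of energy, Theorem \ref{main} gives the frequency $\kappa m\psi(k)$ and the covariance $(\beta\kappa\cL)^{-1}$. However large $J_0$ is, it enters the limit only through $m$.
\end{example}

\section{Dirichlet forms and spin currents}\label{sec:dirichlet}

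The statements of this section are proved in Appendix \ref{app:dirichlet}.

Let $(\mathcal H,\Omega)$ be the GNS representation of $\omega$, with inner product $\langle\cdot|\cdot\rangle$ antilinear in the first variable. Let $K$ be the self-adjoint operator such that $\tau_t(A)=e^{itK}Ae^{-itK}$ and $K\Omega=0$. The KMS condition reads $\omega(BA^*)=\langle e^{-\beta K/2}A\Omega|e^{-\beta K/2}B\Omega\rangle$. With $\phi(u)=(1-e^{-u})/u$, we define the Duhamel product and, for $A\in{\rm Dom}(\delta)$, the Dirichlet form
$$(A,B)_\beta=\langle A\Omega|\phi(\beta K)B\Omega\rangle,\qquad \cD(A)=-i\omega([A^*,\delta A])=\langle A\Omega|K(1-e^{-\beta K})A\Omega\rangle .$$
Here functions of $K$ are understood as quadratic forms. Note that $\cD\geq0$ and $\cD(\tau_tA)=\cD(A)$. The following variant of the Falk--Bruch inequality (see \cite{dls}) holds for any KMS state, in particular for $\omega_{n,h}$.

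\begin{lemma}\label{duhamel}
For $A,B\in{\rm Dom}(\delta)$ and $Y=Y^*\in\mathfrak A$,
\begin{equation}\label{ipp}
\beta(A,\delta B)_\beta=i\omega([A^*,B]),\qquad |(A,Y)_\beta-\omega(A^*Y)|^2\leq\beta\,\cD(A)\,\omega(Y^2).
\end{equation}
\end{lemma}

The only substitute for reflection positivity that we need is a diamagnetic inequality in the spirit of \cite{bfs}. It is read off the permutation representation of the ferromagnet \cite{toth}.

\begin{lemma}{\bf Diamagnetic inequality.}\label{dia}
Let $\Lambda$ be finite and $h\geq0$. For each pair $\{x,y\}\subset\Lambda$, oriented once and for all, let $J_{xy}\geq0$ and let $O_{xy}$ belong to the convex hull of $SO(3)$. Then
$$Z(O)=\Tr\exp\Big(\beta\sum_{\{x,y\}}J_{xy}\,S_x\cdot O_{xy}S_y+\beta hS^3_\Lambda\Big)\leq Z({\rm Id}).$$
\end{lemma}

A \emph{flow} is a real antisymmetric function $b$ on $\Z^d\times\Z^d$ with $\sum_{x,y}|b(x,y)|<\infty$. For $a\in\{1,2\}$ we set
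$$j_a(b)=\sum_{x,y}b(x,y)S^a_xS^3_y,\qquad\cE(b)=\sum_{x\neq y}\frac{b(x,y)^2}{J(x-y)},\qquad\cN(b)=\sum_x\Big(\sum_y|b(x,y)|\Big)^2 .$$
The \emph{current} $j_a(b)$ is self-adjoint and lies in ${\rm Dom}(\delta)$. By the Cauchy--Schwarz inequality, $\cN(b)\leq\bar J\cE(b)$. The next bound is our counterpart of the estimate on antisymmetric functionals in \cite[Section 5]{rv}. It is obtained by differentiating $Z(O)$ twice, as van Engelenburg and Lis do for abelian spins \cite{vel}.

\begin{proposition}\label{current}
There is a constant $C$ such that, for every flow $b$,
$$\omega\big(j_a(b)^2\big)\leq C\,\cE(b),\qquad\cD\big(j_a(b)\big)\leq C\,\cN(b).$$
\end{proposition}

For $g\in\cS$ and real $p\in\cS$ we define
\begin{gather*}
b^g_L(x,y)=L^{-\frac{d-\alpha}2}J(x-y)\big(g(x/L)-g(y/L)\big),\\
I_L(g)=j_1(\Re b^g_L)+j_2(\Im b^g_L),\qquad M_L(p)=L^{-d}\sum_xp(x/L)S^3_x .
\end{gather*}
The equation of motion $\delta S_x=\sum_yJ(x-y)\,S_x\times S_y$ and the commutation relations give the exact identities
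\begin{equation}\label{motion}
L^\alpha\,\delta\Phi_L(f)=I_L(if),\qquad[\Phi_L(f),\Phi_L(f')]=iL^{-\alpha}M_L\big(\Im(\bar ff')\big).
\end{equation}
To separate the scales, fix for $0<\epsilon<1$ an even continuous function $\theta_\epsilon:\R^d\to[0,1]$, equal to $1$ for $\epsilon\leq|z|\leq1/\epsilon$ and to $0$ outside $\epsilon/2\leq|z|\leq2/\epsilon$.

\begin{lemma}\label{sizes}
Let $f,f',g\in\cS$. As $L\to\infty$:

1) $\cE(\Re b^g_L)+\cE(\Im b^g_L)\leq C$, $\cD(I_L(g))\to0$ and $\|[\Phi_L(f),I_L(g)]\|\to0$.

2) $\cD(W_L(tf))\leq CL^{-\alpha}$ for $|t|\leq1$, and $\|W_L(f)W_L(f')-W_L(f+f')\|\leq CL^{-\alpha}$.

3) With $C$ independent of $\epsilon$,
\begin{equation}\label{trunc}
L^{\alpha-d}\sum_{x,y}\Big(1-\theta_\epsilon\Big(\frac{x-y}L\Big)\Big)J(x-y)\,|g(x/L)-g(y/L)|^2\leq C(\epsilon^{2-\alpha}+\epsilon^\alpha).
\end{equation}
\end{lemma}

\section{The spins seen as a random medium}\label{sec:medium}

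We will need to restrict to events and to divide by averages of spins. For this we pass to commuting variables by means of coherent states \cite{lieb}. For a unit vector $u\in\R^3$, let $\Pi(u)$ be the projection of $\mathbb C^{2s+1}$ onto the eigenvector of $u\cdot S$ with eigenvalue $s$. With $du$ the uniform probability on the sphere,
$$(2s+1)\int\Pi(u)\,du=1,\qquad(2s+1)\int(s+1)u\,\Pi(u)\,du=S .$$
Let $\mathcal X$ be the compact space of configurations $(\sigma_x)_{x\in\Z^d}$ with $\sigma_x\in\R^3$ and $|\sigma_x|=s+1$. The formula
$$Q\Big(\prod_xF_x(\sigma_x)\Big)=\bigotimes_x\,(2s+1)\int F_x\big((s+1)u\big)\Pi(u)\,du$$
defines a positive unital map $Q:C(\mathcal X)\to\mathfrak A$. Since its domain is commutative, it satisfies the Schwarz inequality $Q(\bar FF)\geq Q(F)^*Q(F)$. The state $\omega\circ Q$ is a stationary probability measure $\nu$ on $\mathcal X$. We write $\M$ for its expectation and $|\cdot|_p$ for the norm of $L^p(\nu)$.

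Bold letters $\bfm\Phi_L,\bfm I_L,\bfm M_L,\bfm j_a$ denote the random variables obtained by replacing $S_x$ by $\sigma_x$. As they have degree at most one in each $\sigma_x$, the map $Q$ sends them to $\Phi_L,I_L,M_L,j_a$. We also use $\bfm\Phi_L(f)$ and $\bfm M_L(f)$ for bounded functions $f$ with $f(\xi)=O(|\xi|^{-d-\alpha})$.

\begin{proposition}\label{transfer}
1) For every flow $b$, $|\bfm j_a(b)|_2^2\leq C\,\cE(b)$.

2) For $f,g\in\cS$, uniformly in $|t|\leq1$,
$$\M\big[e^{it\bfm\Phi_L(f)}\big]=\omega(W_L(tf))+o(1),\qquad\M\big[e^{it\bfm\Phi_L(f)}\bfm I_L(g)\big]=\omega\big(W_L(tf)I_L(g)\big)+o(1).$$
\end{proposition}

\noindent{\bf Proof.} 1) Expand $Q(\bfm j_a(b)^2)-j_a(b)^2$ as a sum over pairs of bonds. Two disjoint bonds contribute $0$, so the norm of this operator is at most $C\cN(b)\leq C\cE(b)$. It remains to use Proposition \ref{current}.

2) Put $F=e^{it\bfm\Phi_L(f)}$. For $v\in\R^3$, the contractions $Q(e^{iv\cdot\sigma_x})$ and $e^{iv\cdot S_x}$ agree up to first order in $v$, so they differ by at most $C|v|^2$. Taking the product over $x$ gives
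$$\|Q(F)-W_L(tf)\|\leq CL^{-d-\alpha}\sum_x|f(x/L)|^2\leq CL^{-\alpha},$$
which proves the first relation. The sesquilinear form $\Gamma(F_1,F_2)=\omega\big(Q(\bar F_1F_2)-Q(F_1)^*Q(F_2)\big)$ is nonnegative. We have $\Gamma(\bar F,\bar F)\leq CL^{-\alpha}$, because $Q(F)$ is that close to a unitary. Also $\Gamma(\bfm I_L(g),\bfm I_L(g))\leq|\bfm I_L(g)|_2^2\leq C$ by 1) and Lemma \ref{sizes}. Hence $\Gamma(\bar F,\bfm I_L(g))\to0$. Since $\omega(I_L(g)^2)\leq C$, the second relation follows.\qed

\section{Ergodic problems}\label{sec:ergodic}

The measure $\nu$ is not known to be ergodic. However, the average of the spins is deterministic because $m$ is the largest possible magnetization.

\begin{theorem}{\bf Ergodic theorem.}\label{ergth}
As the centered cube $B$ increases to $\Z^d$, $|B|^{-1}\sum_{x\in B}\sigma_x\to me_3$, $\nu$ a.s.
\end{theorem}

\noindent{\bf Proof.} By the multiparameter ergodic theorem, the averages converge a.s.\ to a bounded random vector $V$, and $\M[V]=me_3$ by (F2). Since $\M[\sigma_x\cdot\sigma_y]=\omega(S_x\cdot S_y)$ for $x\neq y$, we have $\M[|V|^2]=\lim|B|^{-2}\omega(S_B\cdot S_B)$. By (F3), this limit is an average of quantities $|\omega'(S_0)|^2$, each of which is at most $P'(0+)^2=m^2$. So $V$ has zero variance.\qed

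\begin{corollary}\label{lln}
Let $p$ and $w$ be real, continuous and rapidly decreasing on $\R^d$ and $\R^{2d}$ respectively. For $c\in\{1,2,3\}$, in $L^2(\nu)$,
$$\bfm M_L(p)\to m\int p,\qquad L^{-2d}\sum_{x,y}w(x/L,y/L)\,\sigma^c_x\sigma^c_y\to m^2\one_{c=3}\iint w .$$
Moreover, $\|(M_L(p)-m\int p)\Omega\|\to0$.
\end{corollary}

\noindent{\bf Proof.} By stationarity, the average of $\sigma$ over any cube whose side tends to infinity converges to $me_3$ in $L^2(\nu)$. Since $\sigma$ is bounded, it suffices to approximate $p$ and $w$ by step functions on a grid of cubes. The last claim follows from the Schwarz inequality for $Q$.\qed

We now combine these limits with the integration by parts formula in \eqref{ipp}.

\begin{proposition}{\bf Ward identities.}\label{ward}
1) For $f,g\in\cS$, uniformly in $|t|\leq1$,
$$\omega\big(W_L(tf)I_L(g)\big)=\frac{itm}\beta\langle f,g\rangle\,\omega(W_L(tf))+o(1).$$
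2) If $g\in\cS$ is real or purely imaginary, $\omega(I_L(g)^2)\to\beta^{-1}m^2\langle g,\cL g\rangle$.
\end{proposition}

\noindent{\bf Proof.} Let $G=L^\alpha\Phi_L(ig)$, so that $\delta G=-I_L(g)$ by \eqref{motion}. Lemma \ref{duhamel} and the bound $\omega(I_L(g)^2)\leq C$ give, for $A\in{\rm Dom}(\delta)$,
\begin{equation}\label{wardgen}
\big|\beta\,\omega(A^*I_L(g))-\omega(i[G,A^*])\big|\leq C\,\cD(A)^{1/2}.
\end{equation}

1) Take $A=W_L(-tf)$, for which $\cD(A)\to0$. By \eqref{motion}, $i[G,\Phi_L(f)]=M_L(f\cdot g)$, and $\|[\Phi_L(f),M_L(f\cdot g)]\|\leq CL^{-(d+\alpha)/2}$. Therefore, in norm,
$$i[G,W_L(tf)]=it\int_0^1W_L(utf)M_L(f\cdot g)W_L((1-u)tf)\,du=it\,W_L(tf)M_L(f\cdot g)+o(1),$$
and Corollary \ref{lln} concludes.

2) Write $g=p$ and $a=1$, or $g=ip$ and $a=2$, with $p$ real. Take $A=I_L(g)$, for which $\cD(A)\to0$. The derivation $L^{(d-\alpha)/2}i[G,\cdot]$ sends $S^a_x$ to $p(x/L)S^3_x$ and $S^3_x$ to $-p(x/L)S^a_x$. After symmetrizing in $(x,y)$, we obtain
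$$\omega(i[G,I_L(g)])=\frac{L^{\alpha-d}}2\sum_{x,y}J(x-y)\big(p(x/L)-p(y/L)\big)^2\,\M[\sigma^a_x\sigma^a_y+\sigma^3_x\sigma^3_y].$$
By \eqref{trunc}, inserting the factor $\theta_\epsilon((x-y)/L)$ changes this sum by at most $C(\epsilon^{2-\alpha}+\epsilon^\alpha)$. By Assumption \ref{decay} and Corollary \ref{lln}, the truncated sum converges to
$$\frac{m^2}2\iint\theta_\epsilon(\xi-\eta)\frac{(p(\xi)-p(\eta))^2}{|\xi-\eta|^{d+\alpha}}\,d\xi\,d\eta,$$
which tends to $m^2\langle g,\cL g\rangle$ as $\epsilon\to0$.\qed

\section{Tightness}\label{sec:tight}

So far, only currents have been bounded. We now bound the field itself, which is usually the task of an infrared bound. We fix an exponent $\gamma$ and a norm:
$$\frac{d+\alpha}2<\gamma<d,\qquad[f]_\gamma=\sup_\xi(1+|\xi|)^\gamma|f(\xi)| .$$

\begin{theorem}\label{tight}
There are events $G_L$ with $\nu(G_L)\to1$ such that, for every bounded $f$ with $f(\xi)=O(|\xi|^{-d-\alpha})$,
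$$\big|\bfm\Phi_L(f)\one_{G_L}\big|_2\leq C\,[f]_\gamma .$$
\end{theorem}

\noindent{\bf Proof.} Fix $a\in\{1,2\}$ and write $\bfm X_L(p)=L^{-(d+\alpha)/2}\sum_xp(x/L)\sigma^a_x$ for real $p$. It is enough to bound $\bfm X_L(p)$. Let $B_R=[-R,R]^d$.

\noindent$\bullet$ Step 1: \emph{a determinant is a current.} To a bounded antisymmetric kernel $w$ supported in $B_R\times B_R$, $R\geq1$, we associate the flow $b_L[w](x,y)=L^{-(3d+\alpha)/2}w(x/L,y/L)$. It involves at most $C(RL)^{2d}$ bonds, on each of which $1/J\leq C(RL)^{d+\alpha}$. Proposition \ref{transfer} thus gives
\begin{equation}\label{kernel}
\big|\bfm j_a(b_L[w])\big|_2\leq CR^{\frac{3d+\alpha}2}\|w\|_\infty .
\end{equation}
For the kernel $(p\wedge q)(\xi,\eta)=p(\xi)q(\eta)-q(\xi)p(\eta)$, we have
\begin{equation}\label{det}
\bfm j_a(b_L[p\wedge q])=\bfm X_L(p)\bfm M_L(q)-\bfm X_L(q)\bfm M_L(p).
\end{equation}

\noindent$\bullet$ Step 2: \emph{chaining to infinity.} For $l\geq0$, let $q_l$ be the multiple of $\one_{B_{2^l}}$ such that $L^{-d}\sum_xq_l(x/L)=1$. Then $\|q_l\|_\infty\leq C2^{-ld}$, and $\bfm M_L(q_l)$ is the average of $\sigma^3$ over the cube of radius $2^lL$. We set
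$$G_L=\{\bfm M_L(q_l)\geq m/2\text{ for all }l\geq0\},\qquad Y_l=\frac{\bfm X_L(q_l)}{\bfm M_L(q_l)}\,\one_{G_L},$$
with $Y_l=0$ off $G_L$. By Theorem \ref{ergth}, $\nu(G_L)\to1$ and, for fixed $L$, $Y_l\to0$ a.s.\ as $l\to\infty$. By \eqref{kernel} and \eqref{det},
$$|Y_l-Y_{l+1}|_2\leq\frac4{m^2}\big|\bfm j_a(b_L[q_l\wedge q_{l+1}])\big|_2\leq C2^{-l(d-\alpha)/2}.$$
These bounds are summable because $\alpha<d$. Hence $|Y_l|_2\leq C2^{-l(d-\alpha)/2}$.

\noindent$\bullet$ Step 3: \emph{general functions.} If $p$ is supported in $B_{2^l}$, then \eqref{det} gives, on $G_L$,
$$\bfm X_L(p)=Y_l\,\bfm M_L(p)+\frac{\bfm j_a(b_L[p\wedge q_l])}{\bfm M_L(q_l)} .$$
Since $|\bfm M_L(p)|\leq C2^{ld}\|p\|_\infty$, we deduce $|\bfm X_L(p)\one_{G_L}|_2\leq C2^{l(d+\alpha)/2}\|p\|_\infty$. A general $p$ is the sum of its restrictions to $B_1$ and to the sets $B_{2^l}\setminus B_{2^{l-1}}$, where it is bounded by $C2^{-l\gamma}[p]_\gamma$. The resulting series converges because $\gamma>(d+\alpha)/2$.\qed

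\section{Absence of correctors}\label{sec:corr}

The next theorem plays the role of a Boltzmann--Gibbs principle. It involves no time average.

\begin{theorem}\label{replace}
For every $g\in C_c^\infty(\R^d;\mathbb C)$,
$$\lim_{L\to\infty}\big|\big(\bfm I_L(g)-m\,\bfm\Phi_L(\cL g)\big)\one_{G_L}\big|_1=0 .$$
\end{theorem}

\noindent{\bf Proof.} By linearity, it suffices to prove that $|(\bfm j_a(b^g_L)-m\bfm X_L(\cL g))\one_{G_L}|_1\to0$ for real $g$, in the notations of Section \ref{sec:tight}.

\noindent$\bullet$ Step 1: \emph{very short and very long bonds.} Let $b^{g,\epsilon}_L(x,y)=\theta_\epsilon((x-y)/L)\,b^g_L(x,y)$. By Proposition \ref{transfer} and \eqref{trunc},
$$\big|\bfm j_a(b^g_L)-\bfm j_a(b^{g,\epsilon}_L)\big|_2^2\leq C(\epsilon^{2-\alpha}+\epsilon^\alpha).$$
The kernel $w_\epsilon(\xi,\eta)=\theta_\epsilon(\xi-\eta)|\xi-\eta|^{-d-\alpha}(g(\xi)-g(\eta))$ is continuous, antisymmetric and compactly supported. By Assumption \ref{decay}, $b^{g,\epsilon}_L-b_L[w_\epsilon]$ is of the form $b_L[w]$, where $w$ has a fixed compact support and $\|w\|_\infty\to0$ as $L\to\infty$. So \eqref{kernel} gives $|\bfm j_a(b^{g,\epsilon}_L)-\bfm j_a(b_L[w_\epsilon])|_2\to0$.

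\noindent$\bullet$ Step 2: \emph{bonds of macroscopic length.} Let $w$ be a continuous, antisymmetric, compactly supported kernel, and set ${\rm div}\,w(\xi)=\int w(\xi,\eta)\,d\eta$. We claim that
\begin{equation}\label{macro}
\big|\big(\bfm j_a(b_L[w])-m\bfm X_L({\rm div}\,w)\big)\one_{G_L}\big|_1\to0 .
\end{equation}
If $w=p\wedge q$ with $p,q$ continuous and compactly supported, then by \eqref{det} the difference equals
$$\bfm X_L(p)\Big(\bfm M_L(q)-m\int q\Big)-\bfm X_L(q)\Big(\bfm M_L(p)-m\int p\Big).$$
The claim then follows from Theorem \ref{tight}, Corollary \ref{lln} and the Cauchy--Schwarz inequality. By the Stone--Weierstrass theorem and antisymmetrization, a general $w$ is a uniform limit of finite sums of such kernels, with supports in a fixed cube. For such supports, the left-hand side of \eqref{macro} is at most $C\|w\|_\infty$, by \eqref{kernel} and Theorem \ref{tight}. This proves the claim.

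\noindent$\bullet$ Step 3: \emph{removing the cutoff.} The function $\cL g-{\rm div}\,w_\epsilon$ is the integral \eqref{defL} with the extra factor $1-\theta_\epsilon(z)$. The region $|z|<\epsilon$ contributes at most $C\epsilon^{2-\alpha}$, and only for $\xi$ in a fixed bounded set. The region $|z|>1/\epsilon$ contributes at most $C\epsilon^\alpha|g(\xi)|+C(|\xi|+1/\epsilon)^{-d-\alpha}$. Hence $[\cL g-{\rm div}\,w_\epsilon]_\gamma\to0$ as $\epsilon\to0$. We apply Theorem \ref{tight} to this difference and \eqref{macro} to $w_\epsilon$, then let $L\to\infty$ and finally $\epsilon\to0$.\qed

\section{Homogenization}\label{sec:homog}

We prove Theorem \ref{main}, beginning with the law at a single time.

\medskip
\noindent{\bf 1) Equal times.} We use Stein's characterization of the Gaussian law. Fix $f\in\cS$ and set $\chi_L(t)=\M[e^{it\bfm\Phi_L(f)}\one_{G_L}]$ for $t\in[0,1]$. Let $g\in C_c^\infty$. By Theorems \ref{tight} and \ref{replace}, and because $|\bfm I_L(g)\one_{G_L^c}|_1\leq C\nu(G_L^c)^{1/2}\to0$, we have
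$$\Big|\chi_L'(t)-\frac im\M\big[e^{it\bfm\Phi_L(f)}\bfm I_L(g)\big]\Big|\leq C[f-\cL g]_\gamma+o(1),$$
uniformly in $t$, with $C$ independent of $g$. Propositions \ref{transfer} and \ref{ward} turn this into
$$\limsup_{L\to\infty}\sup_{0\leq t\leq1}\Big|\chi_L'(t)+\frac t\beta\langle f,g\rangle\chi_L(t)\Big|\leq C[f-\cL g]_\gamma .$$
By Lemma \ref{dense}, we can choose $g$ so that $[f-\cL g]_\gamma$ is arbitrarily small and $\langle f,g\rangle$ is arbitrarily close to $\|f\|_-^2$. Hence $\chi_L'(t)+t\beta^{-1}\|f\|^2_-\chi_L(t)\to0$ uniformly on $[0,1]$. Since $\chi_L(0)\to1$, we conclude that
\begin{equation}\label{static}
\omega(W_L(f))=\chi_L(1)+o(1)\to e^{-\|f\|_-^2/2\beta}=\E\big[e^{i\Xi(f)}\big].
\end{equation}

\medskip
\noindent{\bf 2) Convergence of vectors.} We use convergence in varying Hilbert spaces, in the manner of \cite{trotter,ks}. Let $\mathcal G$ be the complex $L^2$ space of the $\sigma$-field generated by $\Xi$. For $v_L\in\mathcal H$ and $V\in\mathcal G$, we write $v_L\rightsquigarrow V$ if
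$$\|v_L\|\to\|V\|\quad\text{and}\quad\langle W_L(f)\Omega|v_L\rangle\to\E\big[e^{-i\Xi(f)}V\big]\text{ for all }f\in\cS .$$
By \eqref{static} and Lemma \ref{sizes}, $W_L(f)\Omega\rightsquigarrow e^{i\Xi(f)}$. So if $v_L\rightsquigarrow V$, then for every finite linear combination
\begin{equation}\label{approx}
\Big\|v_L-\sum_lc_lW_L(f_l)\Omega\Big\|\to\Big\|V-\sum_lc_le^{i\Xi(f_l)}\Big\| .
\end{equation}
The combinations with $f_l\in\cS_0$ are dense in $\mathcal G$, because $\cS_0$ is dense in $\mathcal K$ (Lemma \ref{dense}). Approximating by means of \eqref{approx}, we obtain two properties.

(P1) The convergence $\rightsquigarrow$ is preserved by linear combinations, and it implies the convergence of inner products.

(P2) Let $T_L$ and $T$ be unitary operators on $\mathcal H$ and $\mathcal G$ such that $T_LW_L(f)\Omega\rightsquigarrow Te^{i\Xi(f)}$ for all $f\in\cS_0$. Then $v_L\rightsquigarrow V$ implies $T_Lv_L\rightsquigarrow TV$.

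By Lemma \ref{sizes}, (P2) applies to $T_L=W_L(f)$ and the multiplication by $e^{i\Xi(f)}$, for any $f\in\cS$. Next, Gaussian integration by parts gives
$$\E\big[e^{i\Xi(f)}m\Xi(\cL g)\big]=\frac{im}\beta\langle f,g\rangle\,\E\big[e^{i\Xi(f)}\big],\qquad\E\big[(m\Xi(\cL g))^2\big]=\frac{m^2}\beta\langle g,\cL g\rangle .$$
These are exactly the limits found in Proposition \ref{ward}. Therefore
\begin{equation}\label{strong}
I_L(g)\Omega\rightsquigarrow m\,\Xi(\cL g),
\end{equation}
first for real or purely imaginary $g$, and then for all $g\in\cS$ by (P1).

\medskip
\noindent{\bf 3) Dynamics.} Let $K_L=L^\alpha K$, and let $U_t$ be the unitary group on $\mathcal G$ defined by $U_te^{i\Xi(f)}=e^{i\Xi(f_t)}$, where $f_t=e^{itm\cL}f$. For $f\in\cS$, we have $W_L(f)\in{\rm Dom}(\delta)$. By \eqref{motion} and Lemma \ref{sizes},
$$L^\alpha\delta W_L(f)=i\int_0^1W_L(uf)I_L(if)W_L((1-u)f)\,du=iW_L(f)I_L(if)+o(1)$$
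in norm. With \eqref{strong} and (P2), this gives the convergence of the generators:
\begin{equation}\label{gen}
iK_LW_L(f)\Omega\rightsquigarrow i\,e^{i\Xi(f)}\,\Xi(im\cL f).
\end{equation}

Now fix $f\in\cS_0$ and $t>0$; the case $t<0$ is identical. The map $u\mapsto V(u)=e^{i\Xi(f_u)}$ is of class $C^1$ in $\mathcal G$. Since $f_u\in\cS_0$, \eqref{gen} reads $iK_LW_L(f_u)\Omega\rightsquigarrow V'(u)$. Let $u_l=lt/N$ for $0\leq l\leq N$, and let $v_L(u)\in{\rm Dom}(K)$ be the piecewise linear interpolation of the vectors $W_L(f_{u_l})\Omega$. Differentiating $u\mapsto e^{i(t-u)K_L}v_L(u)$ gives
$$\big\|e^{itK_L}W_L(f)\Omega-W_L(f_t)\Omega\big\|\leq\int_0^t\|v_L'(u)-iK_Lv_L(u)\|\,du .$$
For fixed $N$, the integrand is bounded uniformly in $L$ and $u$. At $u=(1-\lambda)u_l+\lambda u_{l+1}$, by (P1), it converges as $L\to\infty$ to
$$\Big\|\frac{V(u_{l+1})-V(u_l)}{u_{l+1}-u_l}-(1-\lambda)V'(u_l)-\lambda V'(u_{l+1})\Big\| .$$
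This tends to $0$ as $N\to\infty$, uniformly in $l$ and $\lambda$. Hence $e^{itK_L}W_L(f)\Omega\rightsquigarrow U_te^{i\Xi(f)}$, and (P2) yields
\begin{equation}\label{group}
v_L\rightsquigarrow V\quad\Longrightarrow\quad e^{itK_L}v_L\rightsquigarrow U_tV .
\end{equation}
The expectation in \eqref{mainone} equals $\langle\Omega|\prod_le^{it_lK_L}W_L(f_l)e^{-it_lK_L}\Omega\rangle$. We apply (P2) and \eqref{group} to the factors one after the other. The limit is $\E\big[\prod_l\exp\big(i\Xi(e^{it_lm\cL}f_l)\big)\big]$, which proves \eqref{mainone}.

\medskip
\noindent{\bf 4) Response function.} Set $r_L(t)=L^\alpha\omega\big(i[\Phi_L(f),\tau_{tL^\alpha}\Phi_L(f')]\big)$. By \eqref{motion}, $r_L(0)\to-m\Im\int\bar ff'$. Let $A=\tau_{tL^\alpha}I_L(if')$. Then \eqref{motion} and Lemma \ref{duhamel} give
$$r_L'(t)=L^\alpha\omega\big(i[\Phi_L(f),A]\big)=-\beta(A,I_L(if))_\beta=-\beta\,\omega(A\,I_L(if))+o(1),$$
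where the error is uniform in $t$ because $\cD(A)=\cD(I_L(if'))\to0$. So $r_L'$ is uniformly bounded and, by \eqref{strong} and \eqref{group},
$$r_L'(t)\to-\beta m^2\,\E\big[\Xi(i\cL f'_t)\,\Xi(i\cL f)\big]=-m^2\langle f,\cL f'_t\rangle=\frac d{dt}\Big(-m\Im\int\bar ff'_t\Big).$$
Integrating in time, we find
$$L^\alpha\omega\big([\Phi_L(f),\tau_{tL^\alpha}\Phi_L(f')]\big)\to im\Im\int\bar ff'_t .$$
Finally, $S^-_L(f)=L^{(d+\alpha)/2}(\Phi_L(f)-i\Phi_L(if))$. Adding the four corresponding terms gives $2m\int\bar ff'_t$, which is \eqref{maintwo}.\qed

\appendix
\section*{Appendix}
\section{An auxiliary lemma}

\begin{lemma}\label{dense}
The space $\cS_0$ is dense in $\mathcal K$. For every $f\in\cS$, there are $g_l\in C_c^\infty$ such that $[f-\cL g_l]_\gamma\to0$ and $\langle f,g_l\rangle\to\|f\|_-^2$.
\end{lemma}

\noindent{\bf Proof.} By the Hardy--Littlewood--Sobolev inequality and because $\gamma>(d+\alpha)/2$, we have $\|f\|_-\leq C\|f\|_{L^{2d/(d+\alpha)}}\leq C[f]_\gamma$. Choose $\zeta\in\cS$ with $\hat\zeta=1$ near $0$, and put $\zeta_R=R^{-d}\zeta(\cdot/R)$. Then $f^R=f-f*\zeta_R$ belongs to $\cS_0$ and, as $R\to\infty$,
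$$[f-f^R]_\gamma\leq[\zeta_R]_\gamma\int(1+|\eta|)^\gamma|f(\eta)|\,d\eta\leq CR^{\gamma-d}\to0 .$$
This proves the first claim. Since $\psi$ is smooth away from $0$, $f^R=\cL g^R$ for some $g^R\in\cS$. Splitting \eqref{defL} at $|z|=(1+|\xi|)/2$ shows that $(1+|\xi|)^{d+\alpha}|\cL g(\xi)|$ is bounded by a Schwartz seminorm of $g$. So we obtain $g_l$ by approximating $g^R$ in $\cS$ by compactly supported functions. Finally, $\langle f,g_l\rangle=\langle f,\cL g_l\rangle_-\to\|f\|_-^2$.\qed

\section{Proofs of Section \ref{statement}}

\noindent{\bf Proof of Lemma \ref{lowT}.} The recursion on blocks goes back to Dyson's treatment of hierarchical models \cite{dyson69}. Let $\rho$ be the Gibbs density matrix of $\Lambda=\{1,\dots,2^n\}^d$ with free boundary conditions and $h=0$, and let $\langle\cdot\rangle$ be its expectation. In this proof, constants do not depend on $n$ or on $\beta\geq1$. Define the operator $\ell_B\geq0$ by $S_B\cdot S_B=\ell_B(\ell_B+1)$.

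\noindent$\bullet$ \textit{Two blocks.} Let $B,B'\subset\Lambda$ be disjoint, with $|B|=|B'|=v$ and $J\geq\kappa>0$ between them. We claim that
\begin{equation}\label{pair}
\langle\ell_B\ell_{B'}-S_B\cdot S_{B'}\rangle\leq\frac{2\log(2sv+1)}{\beta\kappa}+C\beta^{1/2}v^{3/2}.
\end{equation}
For unit vectors $u,u'$, the matrix $uu'^T$ is the average of the rotations sending $u'$ to $u$. We apply Lemma \ref{dia} with $O_{xy}={\rm Id}+\frac\kappa{J(x-y)}(uu'^T-{\rm Id})$ on $B\times B'$ and $O_{xy}={\rm Id}$ elsewhere. Together with the Gibbs variational principle, this gives, for every density matrix $\varrho$,
\begin{equation}\label{entropy}
\beta\kappa\Tr\varrho\big((u\cdot S_B)(u'\cdot S_{B'})-S_B\cdot S_{B'}\big)\leq\Tr\varrho(\log\varrho-\log\rho).
\end{equation}
Let $F_B(u)$ be $2\ell_B+1$ times the projection onto the kernel of $\ell_B-u\cdot S_B$, and let $F=F_B(u)F_{B'}(u')$. Then $0\leq F\leq(2sv+1)^2$ and, by Schur's lemma, $\iint F\,du\,du'=1$. So $\pi(u,u')=\langle F\rangle$ is a probability density. We choose $\varrho=\rho^{1/2}F\rho^{1/2}/\pi$. Since $\varrho\leq(2sv+1)^2\rho/\pi$ and the logarithm is operator monotone, the right-hand side of \eqref{entropy} is at most $\log((2sv+1)^2/\pi)$. We integrate against $\pi$ and use $\iint\pi\log\pi\geq0$. With $F^{ac}=\iint u^au'^cF\,du\,du'$, the result is
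$$\sum_{a,c=1}^3\Tr\big(\rho^{1/2}F^{ac}\rho^{1/2}S_B^aS_{B'}^c\big)-\langle S_B\cdot S_{B'}\rangle\leq\frac{2\log(2sv+1)}{\beta\kappa}.$$
Now $\|F^{ac}\|\leq1$ and $\sum_{a,c}F^{ac}S^a_BS^c_{B'}=\ell_B\ell_{B'}$. So the first sum differs from $\langle\ell_B\ell_{B'}\rangle$ by at most $\sum_{a,c}\|[\rho^{1/2},S^a_BS^c_{B'}]\|_{HS}$, where $HS$ denotes the Hilbert--Schmidt norm. In an eigenbasis of $\rho$, the inequality $4(\sqrt x-\sqrt y)^2\leq(x-y)\log(x/y)$ gives
$$\|[\rho^{1/2},S^a_B]\|^2_{HS}\leq\frac\beta4\langle[S^a_B,[H,S^a_B]]\rangle\leq C\beta v .$$
The same holds for $B'$. The Leibniz rule and $\|S^a_B\|=sv$ then prove \eqref{pair}.

\noindent$\bullet$ \textit{Recursion.} Bisect $\Lambda$ repeatedly, along each coordinate in turn. This partitions $\Lambda$ into blocks of volume $v=2^l$ and diameter at most $Cv^{1/d}$. Let $\mu_v=|\Lambda|^{-1}\sum_B\langle\ell_B\rangle$, the sum running over the blocks of volume $v$. If $B,B'$ are the two halves of a block, then $\ell_B$, $\ell_{B'}$ and $\ell_{B\cup B'}$ commute, $D=\ell_B+\ell_{B'}-\ell_{B\cup B'}\geq0$, and
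$$2(\ell_B\ell_{B'}-S_B\cdot S_{B'})=D(\ell_B+\ell_{B'}+\ell_{B\cup B'}+1)\geq D^2 .$$
Using \eqref{pair} with $\kappa=C^{-1}v^{-1-\alpha/d}$, we get
$$\mu_v-\mu_{2v}\leq C\big(\beta^{-1}v^{\alpha/d-1}\log2v\big)^{1/2}+C(\beta/v)^{1/4}.$$
Summing over the scales gives $\mu_{|\Lambda|}\geq\mu_{v_0}-C\beta^{-1/2}-C(\beta/v_0)^{1/4}$ for every dyadic $v_0\leq|\Lambda|$.

\noindent$\bullet$ \textit{First scale.} The free energy is at most the ground state energy, and the entropy is at most $|\Lambda|\log(2s+1)$. Hence $\sum_{\{x,y\}}J(x-y)\langle s^2-S_x\cdot S_y\rangle\leq C|\Lambda|/\beta$, each term being nonnegative. In a block of volume $v_0$,
$$\sum_{x\neq y\in B}(s^2-S_x\cdot S_y)=sv_0(sv_0+1)-\ell_B(\ell_B+1)\geq sv_0(sv_0-\ell_B).$$
Therefore $s-\mu_{v_0}\leq Cv_0^{\alpha/d}/\beta$. Taking $v_0$ of order $\beta^\vartheta$ with $1<\vartheta<d/\alpha$, we find that $\liminf_n\langle\ell_\Lambda\rangle/|\Lambda|\to s$ as $\beta\to\infty$.

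\noindent$\bullet$ \textit{Conclusion.} By rotation invariance, $\langle e^{\beta hS^3_\Lambda}\rangle\geq\langle e^{\beta h\ell_\Lambda}\rangle/(2s|\Lambda|+1)$. Since $S^3_\Lambda$ commutes with the Hamiltonian, Jensen's inequality gives $P(h)-P(0)\geq h\liminf_n\langle\ell_\Lambda\rangle/|\Lambda|$. As $m\leq s$, the lemma follows.\qed

\section{Proofs of Section \ref{sec:dirichlet}}\label{app:dirichlet}

\noindent{\bf Proof of Lemma \ref{duhamel}.} The identity follows from $(\delta B)\Omega=iKB\Omega$, the relation $u\phi(u)=1-e^{-u}$ and the KMS condition. For the inequality, observe that $\phi(u)$ lies between $1$ and $e^{-u}$ and is at most their mean. Hence
$$|1-\phi(u)|^2\leq(1-e^{-u})^2\leq u(1-e^{-u})\,\frac{1+e^{-u}}2 .$$
We apply the Cauchy--Schwarz inequality in the spectral representation of $\beta K$, and use $\frac12\langle Y\Omega|(1+e^{-\beta K})Y\Omega\rangle=\omega(Y^2)$.\qed

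\vspace{2mm}
\noindent{\bf Proof of Lemma \ref{dia}.} Since $Z$ is convex, we may assume that $O_{xy}\in SO(3)$. We realize the spin at $x$ on the symmetric subspace of $2s$ spins one-half $\mathfrak s_{x,i}$, with $S_x=\sum_i\mathfrak s_{x,i}$. The projection onto the product of these subspaces is an average of permutations of the tensor factors. Let $T_{xi,yj}$ be the transposition of two factors, which equals $2\mathfrak s_{x,i}\cdot\mathfrak s_{y,j}+\frac12$. Then
$$S_x\cdot O_{xy}S_y+s^2=\frac12\sum_{i,j}U_{yj}\,T_{xi,yj}\,U_{yj}^*,$$
where $U_{yj}\in SU(2)$ acts on the factor $(y,j)$ and implements $O_{xy}$. We take $U_{yj}=1$ when $O_{xy}={\rm Id}$.

Now expand the exponential in a Dyson series around $\beta hS^3_\Lambda$. This writes $Z(O)$ as a sum and integral, with nonnegative weights independent of $O$, of traces
$$\Tr\big(\varpi\,e^{t_0hS^3_\Lambda}A_1e^{t_1hS^3_\Lambda}\cdots A_re^{t_rhS^3_\Lambda}\big),\qquad t_l\geq0,\quad\sum_lt_l=\beta,$$
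where $\varpi$ is a permutation and each $A_l$ is a conjugated transposition. The operator inside the trace is a permutation of the factors, independent of $O$, times a tensor product of $2\times2$ matrices. So its trace factorizes over the cycles of that permutation. A cycle of length $q$ contributes the trace on $\mathbb C^2$ of a product of unitaries and of matrices $e^{th\mathfrak s^3}$, whose times $t$ add up to $q\beta$. By H\"older's inequality for Schatten norms, the modulus of this contribution is at most $\Tr e^{q\beta h\mathfrak s^3}$, which is its value for $O={\rm Id}$.\qed

\vspace{2mm}
\noindent{\bf Proof of Proposition \ref{current}.} Write $j=j_a(b)$ and $B_x=\sum_y|b(x,y)|$. A term of $[j,[H,j]]$ involves a bond $e$ of $j$, a bond $e'$ of $H$ meeting $e$, and a bond of $j$ meeting $e\cup e'$. Therefore
$$\|[j,[H,j]]\|\leq C\sum_{x,y,z}|b(x,y)|\,J(x-z)\,(B_x+B_y+B_z)\leq3C\bar J\sum_xB_x^2,$$
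which proves the second bound. The same count gives $\|[j,[H_{n,h},j]]\|\leq C\cN(b)$ on the torus, uniformly in $n$ and $h\leq1$.

For the first bound, suppose that $b$ has finite support and work in the state $\omega_{n,h}$ with $n$ large. Let $\mathsf A$ be the antisymmetric matrix such that $u\cdot\mathsf Au'=u^au'^3-u^3u'^a$. We apply Lemma \ref{dia} with the couplings $J_n$ and
$$O_{xy}=\exp\Big(t\,\frac{b(x,y)}{J_n(x-y)}\mathsf A\Big).$$
The partition function is maximal at $t=0$, so its second derivative there is nonpositive:
$$\beta^2(j,j)_\beta+\beta\sum_{\{x,y\}}\frac{b(x,y)^2}{J_n(x-y)}\,\omega_{n,h}(S_x\cdot\mathsf A^2S_y)\leq0 .$$
As $J_n\geq J$ and $\|S_x\cdot\mathsf A^2S_y\|\leq2s^2$, this gives $(j,j)_\beta\leq s^2\cE(b)/\beta$. Lemma \ref{duhamel} with $A=Y=j$ then yields
$$\omega_{n,h}(j^2)\leq2(j,j)_\beta+\beta\cD(j)\leq C\cE(b).$$
This inequality passes to the limit $\omega$. A general flow is treated by truncating its support, since the truncated currents converge in norm.\qed

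\vspace{2mm}
\noindent{\bf Proof of Lemma \ref{sizes}.} For $g\in\cS$ and $q\in\{1,2\}$,
\begin{equation}\label{incr}
\sum_x|g((x+z)/L)-g(x/L)|^q\leq CL^d\min(1,|z|/L)^q .
\end{equation}
So the left-hand side of \eqref{trunc} is at most
$$CL^{\alpha-2}\sum_{|z|<\epsilon L}|z|^2J(z)+CL^\alpha\sum_{|z|>L/\epsilon}J(z)\leq C(\epsilon^{2-\alpha}+\epsilon^\alpha),$$
which proves 3). The same computation with $\epsilon=1$ bounds the energies in 1).

Next, set $\eta_L=\sum_zJ(z)\min(1,|z|/L)\leq CL^{-\min(\alpha,1)}\log2L$. By Minkowski's inequality and \eqref{incr}, $\cN(b^g_L)^{1/2}\leq CL^{\alpha/2}\eta_L$. This tends to $0$ because $\alpha<2$. Since $\cD^{1/2}$ is a seminorm, Proposition \ref{current} gives $\cD(I_L(g))\to0$. By \eqref{incr} with $q=1$,
$$\|[\Phi_L(f),I_L(g)]\|\leq CL^{-\frac{d+\alpha}2}\sum_{x,y}|b^g_L(x,y)|\leq C\eta_L\to0 .$$

For 2), write $W=W_L(tf)$. Bond by bond, $-i[W^*,\delta W]=W^*HW+WHW^*-2H$, and Taylor's formula bounds each term by its double commutator with $t\Phi_L(f)$. Hence
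$$\cD(W)\leq CL^{-d-\alpha}\sum_{x,y}J(x-y)\big(|f(x/L)|+|f(y/L)|\big)^2\leq CL^{-\alpha}.$$
The last claim follows from \eqref{motion} and the inequality $\|e^{iA}e^{iB}-e^{i(A+B)}\|\leq\frac12\|[A,B]\|$, valid for self-adjoint $A$ and $B$.\qed

\end{document}
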